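\documentclass[11pt,a4paper,leqno]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.05in]{geometry}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\J}{\mathbb J}
\newcommand{\M}{\mathcal M}
\newcommand{\A}{\mathcal A}
\newcommand{\W}{\mathcal W}
\newcommand{\D}{\mathcal D}
\newcommand{\B}{\mathfrak B}
\newcommand{\bb}{\mathbf b}
\newcommand{\cc}{\mathbf c}
\newcommand{\one}{\mathbf 1}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\Norm}[1]{\Bigl\lVert #1\Bigr\rVert}
\newcommand{\dd}{\,\mathrm d}
\DeclareMathOperator{\supp}{supp}
\allowdisplaybreaks[1]

\begin{document}

\title{\textbf{Endpoint estimates for the helical maximal function\\ in all dimensions}}
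\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $A_t$ be the average over the $t$-dilate of a smooth nondegenerate curve in $\R^n$, $n\ge3$. For $p_n=(3n-1)/2$ and $q_n=np_n/(n-1)$ we prove the strong type endpoint inequality
\[
 \Norm{\sup_{1\le t\le2}|A_tf|}_{L^{q_n}(\R^n)}\le C\norm{f}_{L^{p_n}(\R^n)}.
\]
For the helix this is an $L^4\to L^6$ bound. We also obtain the two critical edges that meet at this point, and so determine the $L^p\to L^q$ type set exactly.
\end{abstract}

\section{Introduction}
\subsection{Background and main results}

Let $\gamma$ be a smooth curve in $\R^n$ with $\det(\gamma',\dots,\gamma^{(n)})\ne0$ everywhere. Let $\chi\ge0$ be a nonzero continuous function with compact support in the open parameter interval. For Schwartz functions $f$, put
\[
 A_tf(x)=\int f(x-t\gamma(s))\chi(s)\dd s,
 \qquad \M f(x)=\sup_{1\le t\le2}|A_tf(x)|.
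\]
We ask for which exponents
\begin{equation}\label{eq:main}
 \norm{\M f}_{L^q(\R^n)}\le C\norm f_{L^p(\R^n)}.
\end{equation}
Standard examples confine $(1/p,1/q)$ to the closed triangle $\mathcal T_n$ with vertices $(0,0)$, $(1/n,1/n)$ and $(1/p_n,1/q_n)$, where
\[
 p_n=\frac{3n-1}2,\qquad q_n=\frac{n(3n-1)}{2(n-1)}.
\]

On the diagonal, \eqref{eq:main} holds exactly for $p>n$. This is due to Bourgain \cite{Bou} for $n=2$. The case $n=3$ was settled by Ko, Lee and Oh \cite{KLO1} and by Beltran, Guo, Hickman and Seeger \cite{BGHS}, after work of Pramanik and Seeger \cite{PS}. Gan, Maldague and Oh \cite{GMO} settled $n=4$. Following partial results in \cite{KLO2,GMO,OW}, Gan, Oh and Shin \cite{GOS} settled all dimensions.

Off the diagonal, the case of the circle is fully understood. Schlag \cite{Sch} obtained the interior of $\mathcal T_2$. Lee \cite{Lee} obtained the open edges and restricted weak type at $(p_2,q_2)=(5/2,5)$, and Lee and Zhao \cite{LZ} recently proved strong type there. For $n=3$, Beltran, Duncan and Hickman \cite{BDH} proved \eqref{eq:main} in the interior of $\mathcal T_3$ and left the endpoints open. To our knowledge, \eqref{eq:main} was not known at any off-diagonal boundary point of $\mathcal T_n$ for any $n\ge3$. These boundary points are the subject of this paper.

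\begin{theorem}\label{thm:main}
Let $n\ge3$. Then \eqref{eq:main} holds whenever
\begin{equation}\label{eq:edge}
 n<p\le p_n,\qquad 1+\frac{n(n-1)}{2q}=\frac{n(n+1)}{2p}.
\end{equation}
In particular, $\M$ is bounded from $L^{p_n}(\R^n)$ to $L^{q_n}(\R^n)$.
\end{theorem}

Interpolation and the necessary conditions then give the whole type set.

\begin{corollary}\label{cor:type}
Let $n\ge3$ and $1\le p,q\le\infty$. Then \eqref{eq:main} holds if and only if $(1/p,1/q)\in\mathcal T_n\setminus\{(1/n,1/n)\}$.
\end{corollary}

Our starting point is the endpoint argument of An, Li and Wang \cite{ALW} for the half-wave maximal function; the same idea appears in \cite{LZ}. They estimate the maximal function of a \emph{product} of two dyadic pieces, gain a power of the frequency ratio, and sum by expanding a square.

For a curve there are three critical parameters. In Section~\ref{sec:pieces} we define pieces $\A_\pi$. Each lives on a dyadic interval $I=[s_I,s_I+\delta]$ and has frequency $\lambda\ge1$ after the corresponding arc is rescaled. Its other parameters form its \emph{shape}, and the sum over shapes will converge geometrically. We compare pieces of the same shape by the metric
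\begin{equation}\label{eq:metric}
 d(\pi,\pi')=|\log(\lambda/\lambda')|+d_{\mathbb H}(s_I+i\delta,\,s_{I'}+i\delta'),
\end{equation}
where $d_{\mathbb H}$ is the hyperbolic distance in the upper half-plane. Thus $e^{d_{\mathbb H}}$ is comparable to $(|s_I-s_{I'}|^2+\delta^2+\delta'^2)/(\delta\delta')$.

\begin{proposition}\label{prop:product}
Assume \eqref{eq:edge}. There are $c,C>0$ such that, for any two pieces $\pi,\pi'$ of the same shape,
\begin{equation}\label{eq:product}
 \Norm{\sup_{1\le t\le2}|\A_\pi f\,\A_{\pi'}f'|}_{q/2}
 \le C\Lambda^C\,\Xi^2\,e^{-c\,d(\pi,\pi')}\norm f_p\norm{f'}_p .
\end{equation}
Here $\Lambda$ and $\Xi$, defined in \eqref{eq:parameters} and \eqref{eq:Xi}, do not depend on $\lambda,\delta,I$ or $\lambda',\delta',I'$.
\end{proposition}

We describe the argument for the principal shape. A piece is roughly constant on translates of a plank with sides $\lambda^{-1}(1,\delta,\dots,\delta^n)$, and its time frequency is $O(\lambda\delta^{-n})$. Its natural size is
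\[
 \delta^{1+\frac{n(n-1)}{2q}-\frac{n(n+1)}{2p}}\,\lambda^{\frac{n-1}p-\frac nq},
\]
and both exponents vanish at $(p_n,q_n)$. We show that a piece concentrates on a few planks. Planks with distant parameters have a small intersection, and the gain survives taking the supremum in $t$ at the larger of the two frequencies. This gives \eqref{eq:product}.

The kernel $e^{-cd}$ is too large to be summed over a hyperbolic plane. We therefore group any $m$ pieces into widely separated clusters, and use \eqref{eq:product} between clusters and decoupling within them. The usual $\varepsilon$-loss becomes $m^\varepsilon$, which the gap between $p$ and $q$ absorbs. The decoupling is weighted by positive averages over thickened curves. These belong to the class of operators being estimated, and their norm $\B$ enters only to a power less than one.

The only deep result that we use is the decoupling theorem of Bourgain, Demeter and Guth \cite{BDG}. Several other ideas are borrowed. The clustering lemma is from Tao's $\varepsilon$-removal argument \cite{Tao}. Lemma~\ref{lem:dec} is a variant of the refined decoupling of Guth, Iosevich, Ou and Wang \cite{GIOW}, proved by the iteration of \cite{PS}; see \cite{CLPY} for another weighted formulation. Frequency decompositions related to ours appear in \cite{BGHS,KLO2,GMO}. The barrier met by pure local smoothing arguments was already passed on the diagonal in \cite{OW,GOS}, and we claim no priority for combining decoupling with positivity.

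\subsection{Organization of the Paper}
Section~\ref{sec:prelim} sets up the decomposition and three general tools. Proposition~\ref{prop:product} is proved in Section~\ref{sec:product}, and Theorem~\ref{thm:main} in Section~\ref{sec:sum}. The appendix derives the exponents and proves Corollary~\ref{cor:type}.

\subsection{AI usage}
This manuscript, including its proofs, was produced by the AI system Claude. It has not been checked by a human expert.

\section{Preliminaries}\label{sec:prelim}
\subsection{Notation and frequency profiles}

Fix $(p,q)$ as in \eqref{eq:edge}. By positivity, compactness and an affine change of parameter, we may assume that $\gamma$ is nondegenerate near $[0,1]$, that $|\gamma(s)-\gamma(s')|\sim|s-s'|$ on $[0,1]$, and that $\chi$ is replaced by $\one_{[1/4,3/4]}$.

Constants may depend on $\gamma$, the exponents and $\varepsilon$. The symbol $\sup_t$ always refers to $1\le t\le2$. We write $\D(h)$ for the closed dyadic subintervals of $[0,1]$ of length $h$, and $s_J$ for the left endpoint of $J$. Fix a Schwartz function $\psi\ge0$ on $\R$ with $\psi\ge1$ on $[-2,2]$ and $\supp\widehat\psi\subset[-1,1]$. When $\psi$ multiplies a function of $(x,t)$, it means $\psi(t)$.

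Put $\Gamma=(\gamma,1)$. The vectors $\Gamma(s),\dots,\Gamma^{(n)}(s)$ form a basis of $\R^{n+1}$, and $\Gamma^{(n+1)}=\sum_{i=1}^ne_i\Gamma^{(i)}$ with smooth coefficients $e_i(s)$. For $z=(x,t)$ and $\zeta=(\xi,\tau)$, write
\[
 z=\sum_{j=0}^nz_j(s)\Gamma^{(j)}(s),\qquad
 g_j(s)=\zeta\cdot\Gamma^{(j)}(s),\qquad
 y(\xi,s)=(g_1(s),\dots,g_n(s)).
\]
Then $z_0=t$, and $z_1,\dots,z_n$ are the coordinates of $x-t\gamma(s)$ in the basis $\gamma'(s),\dots,\gamma^{(n)}(s)$.

A \emph{profile} is a sequence $\bb=(b_0,\dots,b_n)$ with
\[
 b_0=1,\qquad b_{j+1}=b_j/\delta_j,\qquad \delta_0\le\dots\le\delta_{n-1}\le\delta_n=1,
\]
where the $\delta_j$ are powers of two. An index $1\le j\le n$ is a \emph{corner} if $\delta_{j-1}<\delta_j$. For $\delta_1\le h\le1$, let $b_j(h)=\max_{i\ge j}b_ih^{i-j}$. If $\delta_{k-1}\le h\le\delta_k$, this equals $b_kh^{k-j}$ for $j\le k$ and $b_j$ for $j\ge k$. Define
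\[
 |z|_{s,h}=\max_jb_j(h)|z_j(s)|,\qquad |\zeta|^*_{s,h}=\max_j|g_j(s)|/b_j(h).
\]
Since $hb_{j+1}(h)\le b_j(h)\le b_n$, we have $|g_j'(s)|\lesssim h^{-1}b_j(h)|\zeta|^*_{s,h}$. Gronwall's inequality and duality give
\begin{equation}\label{eq:compare}
 |\zeta|^*_{s,h}\sim|\zeta|^*_{s',h},\qquad |z|_{s,h}\sim|z|_{s',h}\qquad\text{if }|s-s'|\lesssim h.
\end{equation}
The function $\psi_{s,h,R}(z)=\prod_j\psi(R^{-1}b_j(h)z_j(s))$ is at least $1$ where $|z|_{s,h}\le R$, and its Fourier transform is supported where $|\zeta|^*_{s,h}\le1/R$.

Let $U_\bb(h,C)$ be the set of $y\in\R^n$ such that
\[
 |y_j|\le Cb_j(h)\ \text{ for all }j,\qquad |y_j|\ge b_j/C\ \text{ for all corners $j$ with }\delta_j\ge h.
\]
It increases with $h$ and $C$. We abbreviate $U_\bb=U_\bb(\delta_1,2^{n+1})$. If $y(\xi,s)\in U_\bb(h,C)$, $j\ge1$ and $\delta_j\ge h$, then \eqref{eq:compare} at scale $\delta_j$, with $\tau$ chosen so that $g_0(s)=0$, gives
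\begin{equation}\label{eq:slow}
 |g_j'(s')|\lesssim_C b_j/\delta_j\qquad\text{for }|s'-s|\le\delta_j.
\end{equation}

\begin{lemma}\label{lem:profile}
\textup{(a)} Let $c_0,\dots,c_n$ be positive, nondecreasing and log-concave. Let $i$ be $0$ or a corner of $\bb$. If $b_j\le c_j$ for $j=i$ and for all corners $j>i$, then $b_j\le c_j$ for all $j\ge i$.

\textup{(b)} There is a partition of unity $\sum_\bb\phi_\bb=1$ on $\R^n$ with $\supp\phi_\bb\subset U_\bb$ and $|\partial^\alpha\phi_\bb|\lesssim_\alpha b^{-\alpha}$, where $b^{-\alpha}=\prod_{j\ge1}b_j^{-\alpha_j}$.

\textup{(c)} For each $\xi$, the set $\{s:y(\xi,s)\in U_\bb(h,C)\}$ is covered by $O_C(1)$ intervals of length $h$. If $y(\xi,s),y(\xi,s')\in U_\bb$ and $|s-s'|\le c\delta_2$ with $c$ small, then $|s-s'|\lesssim\delta_1$.
\end{lemma}

\begin{proof}
(a) The sequence $\log(c_j/b_j)$ is concave between consecutive indices of the stated kind, and nondecreasing after the last one.

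(b) Given $y$, take the least concave nondecreasing majorant of the sequence $0,\log_2|y_1|,\dots,\log_2|y_n|$, and regard its slope after $n$ as zero. It touches the sequence at $0$ and wherever its slope drops. Rounding the slopes up to integers gives a profile with $y\in U_\bb(\delta_1,2^n)$. So these sets cover $\R^n$. By (a), if $U_\bb$ meets $U_\cc$, then $b_j\sim c_j$ for all $j$. Take product bump functions equal to $1$ on $U_\bb(\delta_1,2^n)$ and supported in $U_\bb$, and divide each by their sum.

(c) We show by downward induction on $j\ge1$ that $O_C(1)$ intervals of length $\max(h,\delta_j)$ suffice. This is clear for $j=n$. The step from $j$ to $j-1$ is trivial unless $j$ is a corner and $\delta_j>h$. In that case \eqref{eq:slow} gives $|g_{j-1}'|=|g_j|\gtrsim b_j$ within distance $c\delta_j$ of any point of the set. There the condition $|g_{j-1}|\le Cb_{j-1}(h)=Cb_j\max(h,\delta_{j-1})$ defines an interval of length $O_C(\max(h,\delta_{j-1}))$. The case $j=2$, $h=\delta_1$ gives the last assertion.
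\end{proof}

\subsection{The pieces and their positive majorants}\label{sec:pieces}

Until Section~\ref{sec:close}, fix an interval $\J\subset[0,1]$ and a number $N_*\ge1$, and consider only profiles with $b_n\le N_*$. Implicit constants never depend on $\J$ or $N_*$.

Let $E=n^2+n+1$. A \emph{symbol of type $\bb$} is a function $a(y,s)$ supported in $U_\bb\times\J$ with $|\partial_y^\alpha a|\le b^{-\alpha}$ for $|\alpha|\le E$. For an interval $J$, set
\begin{align*}
 \A_Jf(x,t)&=(2\pi)^{-n}\int_J\int_{\R^n}e^{i(x-t\gamma(s))\cdot\xi}a(y(\xi,s),s)\widehat f(\xi)\dd\xi\dd s,\\
 \W_Jf(x,t)&=\int_{J\cap\J}(|f|*\omega_s)(x-t\gamma(s))\dd s,\qquad
 \omega_s(x)=\frac{b_1\cdots b_n}{(1+|(x,0)|_{s,\delta_1})^{E}}.
\end{align*}
Integration by parts in $y$, and \eqref{eq:compare}, show that for $J\in\D(h)$ with $h\ge\delta_1$,
\begin{equation}\label{eq:majorant}
 |\A_Jf|\lesssim\W_Jf\lesssim h\norm f_\infty,\qquad
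 \W_Jf(z+z')\lesssim(1+|z'|_{s_J,h})^E\,\W_Jf(z).
\end{equation}
Either $\W_Jf>0$ everywhere, or $\W_Jf$ and $\A_Jf$ vanish identically. Terms of the second kind are always discarded. By Lemma~\ref{lem:profile}(c), the multiplier of $\A_J$ is $O(\delta_1)$, so
\begin{equation}\label{eq:L2}
 \norm{\A_Jf(\cdot,t)}_2\lesssim\delta_1\norm f_2\qquad(t\in\R).
\end{equation}

To a profile we attach the numbers
\begin{equation}\label{eq:parameters}
 \delta=\delta_2,\quad \lambda=b_2\delta^2,\quad N=b_n,\quad
 \Lambda=\frac{\delta_1}{\delta_0},\quad K_j=\frac{\delta_j}{\delta_{j-1}},\quad G=\frac{\delta_{n-1}}{\delta_2}.
\end{equation}
Its \emph{shape} is $(\Lambda,K_3,\dots,K_{n-1})$, and $G=K_3\cdots K_{n-1}$. A profile of a given shape is determined by $(\lambda,\delta)$, and also by $(N,\delta_{n-1})$. A \emph{piece} is a pair $\pi=(\bb,I)$ with $I\in\D(\delta)$. We write $\A_\pi$ for $\A_I$, formed with any symbol of type $\bb$. The notation $X\lesssim_\Lambda Y$ means $X\le C\Lambda^CY$.

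Finally, let $\B\ge1$ be such that $\norm{\sup_t\W_{[0,1]}f}_q\le\B\norm f_p$ for all profiles under consideration. Such a number exists by Lemma~\ref{lem:tails}. Put
\begin{equation}\label{eq:Xi}
 \theta=\frac q{2q-2}\in(0,1),\qquad \Xi=\B^{1-\theta}G^{-\theta/q}.
\end{equation}

\subsection{A weighted Bernstein inequality in time}

For $r\ge2$, $v\in\mathbb C$ and $w>0$, let
\[
 \Phi_r(v,w)=|v|^{2r-2}w^{2-r}=|v|^r(|v|/w)^{r-2}.
\]

\begin{lemma}\label{lem:bernstein}
Let $u(x,t)$ be $C^1$ in $t$, let $w>0$ and $N\ge1$, and put $\tilde u=N^{-1}\partial_tu$. For a Borel set $S\subset\R^{n+1}$, let $S^+=S+(\{0\}\times[-1/N,1/N])$. Then
\[
 \Norm{\sup_t\one_S|u|}_q\lesssim
 \Bigl(N\int_{S^+}\bigl(\Phi_q(\psi u,w)+\Phi_q(\psi\tilde u,w)\bigr)\Bigr)^{\theta/q}
 \Norm{\sup_tw}_q^{1-\theta}.
\]
\end{lemma}

\begin{proof}
On an interval $\Delta\subset[1,2]$ of length $1/N$, the fundamental theorem of calculus gives $\sup_\Delta|u|^{2q-2}\lesssim N\int_\Delta(|u|^{2q-2}+|\tilde u|^{2q-2})\dd t$. Put $F=\sup_t\one_S|u|$ and $W=\sup_tw$. Since $w\le W$ on $[1,2]$, the integral $\int\Phi_q(F,W)\dd x$ is bounded by a constant times the expression in large parentheses. Apply H\"older's inequality to $F^q=\Phi_q(F,W)^\theta(W^q)^{1-\theta}$.
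\end{proof}

We always use this with $N=b_n$. Then $N^{-1}\partial_t\A_J$ has the symbol $-iN^{-1}(\xi\cdot\gamma(s))a$, which is a bounded multiple of a symbol of type $\bb$. Hence every estimate below for $u$ applies also to $\tilde u$, with the same weight.

\subsection{Decoupling with locally constant weights}

Let $\mathfrak m(u)=(u,\dots,u^j)$ and $2\le P<\infty$. Suppose that $F_\vartheta$, $\vartheta\in\D(1/K)$, has Fourier support in the set of points $\mathfrak m(u)+\sum_{l=1}^jO(K^{-l})\mathfrak m^{(l)}(u)$ with $u\in\vartheta$. The theorem of \cite{BDG} states that
\begin{equation}\label{eq:BDG}
 \Norm{\sum_\vartheta F_\vartheta}_P\le C_\varepsilon K^{\varepsilon+\left(\frac12-\frac{j(j+1)}{2P}\right)_+}
 \Bigl(\sum_\vartheta\norm{F_\vartheta}_P^2\Bigr)^{1/2}.
\end{equation}
See \cite[Theorem~1.2]{GLYZ} for this form at $P=j(j+1)$; the other exponents follow by the usual interpolation. By Fubini's theorem, \eqref{eq:BDG} also holds on $\R^{n+1}$ if $j$ independent linear functions of the frequency satisfy the support condition. Put
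\[
 D_j=1+\tfrac12j(j+1).
\]

\begin{lemma}\label{lem:dec}
Let $r\ge2$, $C_0\ge1$, $\delta_1\le h\le h'\le1$ and $J_0\in\D(h')$. Let $J$ range over some of the subintervals of $J_0$ in $\D(h)$. Suppose that $v_J\in L^2(\R^{n+1})$ and $w_J>0$ satisfy the following conditions.
\begin{enumerate}
\item[\textup{(i)}] For each $\zeta\in\supp\widehat{v_J}$ there is $s\in J$ with $|g_0(s)|\le C_0b_0(h)$ and $y(\xi,s)\in U_\bb(h,C_0)$.
\item[\textup{(ii)}] $w_J(z+z')\le C_0(1+|z'|_{s_J,h})^Ew_J(z)$ for all $z,z'$.
\end{enumerate}
Then, with $R_j=\max\{1,\min(h',\delta_j)/\max(h,\delta_{j-1})\}$,
\[
 \int\Phi_r\Bigl(\sum_Jv_J,\sum_Jw_J\Bigr)\lesssim_{C_0}
 \Bigl(\frac{h'}h\Bigr)^\varepsilon\prod_{j=2}^nR_j^{(r-D_j)_+}\sum_J\int\Phi_r(v_J,w_J).
\]
\end{lemma}

\begin{proof}
For a dyadic interval $L$, let $v_L,w_L$ be the sums over $J\subset L$. By \eqref{eq:compare}, they satisfy the hypotheses at scale $|L|$ with a bounded multiple of $C_0$. Composing at most $n$ estimates, we may therefore assume that $\delta_{j-1}\le h<h'\le\delta_j$ for one corner $j\ge2$. Put $P=2r-2$ and fix a large power of two $K$. We make three reductions, each used once and each costing a constant that depends on $K$.

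First, $\Phi_r(\sum_1^kv_i,\sum_1^kw_i)\le k^P\sum_1^k\Phi_r(v_i,w_i)$. This settles the case $h'/h\le K^{n+1}$. Otherwise it lets us assume that $h'\le K^{-n}\delta_j$ and that $h'/h$ is a power of $K$.

Second, we replace $w_J(z)$ by $\sup_{z'}w_J(z+z')(1+K^{-n}|z'|_{s_J,h})^{-E}$, which lies between $w_J$ and $C_0K^{nE}w_J$. For $|L|=\ell\ge h$ and $J\subset L$ we then have, uniformly in $K$,
\begin{equation}\label{eq:flat}
 w_J(z+z')\lesssim(1+K^{-n}|z'|_{s_L,\ell})^Ew_J(z).
\end{equation}

Third, we split the functions into $O(K^n)$ parts by a smooth partition of unity at scale $K^{-n}$ in the variable $g_j(s_{J_0})/b_j$. Each multiplier is a one-dimensional convolution with a Schwartz kernel along the vector $\Gamma^{(j)}(s_{J_0})/b_j$. This vector has $|\cdot|_{s_J,h}\le|\cdot|_{s_J,h'}\lesssim1$. So the multiplier is bounded on $L^P(w_J^{2-r})$ by Minkowski's inequality, and it suffices to treat one part. By \eqref{eq:slow}, we may now assume that there is a fixed $\beta$, $|\beta|\sim1$, such that
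\[
 g_j(s)=b_j(\beta+O(K^{-n}))
\]
for all $s\in J_0$ and all $\zeta$ in the Fourier supports.

Let $L\subset J_0$ have length $\ell\ge Kh$, and let $L'$ range over its dyadic subintervals of length $\ell/K$. Define
\[
 X_m(\zeta)=\frac{(-1)^mm!\,g_{j-m}(s_L)}{\beta b_j\ell^m},\qquad1\le m\le j.
\]
Take $\zeta\in\supp\widehat{v_{L'}}$, let $s\in L'$ be given by (i), and put $u=(s-s_L)/\ell$. Then $|g_{j-l}(s)|\le C_0b_j(\ell/K)^l$ for $1\le l\le j$. Taylor expansion about $s$ gives
\[
 X(\zeta)=\mathfrak m(u)+\sum_{l=1}^j\frac{(-1)^lg_{j-l}(s)}{\beta b_j\ell^l}\,\mathfrak m^{(l)}(u)+O(K^{-n}).
\]
This is the support condition in \eqref{eq:BDG}. It persists after multiplication by a translate of $\varphi=\psi_{s_L,\ell,K^n}$, which changes $X$ by $O(K^{-n})$. Apply \eqref{eq:BDG} to the functions $\varphi(\cdot-z^0)v_{L'}$. Then use H\"older's inequality in the form
\[
 \Bigl(\sum_{L'}a_{L'}^2\Bigr)^{P/2}\le w_L(z^0)^{r-2}\sum_{L'}w_{L'}(z^0)^{2-r}a_{L'}^P.
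\]
Divide by $w_L(z^0)^{r-2}$ and integrate in $z^0$. By \eqref{eq:flat},
\[
 \int\varphi(z-z^0)^Pw(z^0)^{2-r}\dd z^0\sim w(z)^{2-r}\int\varphi^P
\]
for $w=w_L$ and for $w=w_{L'}$. We obtain
\[
 \int\Phi_r(v_L,w_L)\le C_\varepsilon K^{\varepsilon+(r-D_j)_+}\sum_{L'}\int\Phi_r(v_{L'},w_{L'}),
\]
with $C_\varepsilon$ independent of $K$. Choose $K$ with $K^\varepsilon\ge C_\varepsilon$ and iterate.
\end{proof}

\subsection{A clustering lemma}

The following is a metric space version of the sparse covering lemma in \cite{Tao}.

\begin{lemma}\label{lem:cluster}
Let $A>2$ and $\varepsilon,\rho_0>0$. A set $S$ of $m$ points in a metric space can be partitioned into $O_\varepsilon(m^\varepsilon)$ classes with the following property. Each class is covered by balls of a common radius $\rho\in[\rho_0,C_{A,\varepsilon}\rho_0]$ whose centers lie in $S$ and are $A\rho$-separated.
\end{lemma}

\begin{proof}
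Let $k=\lceil1/\varepsilon\rceil$ and $\rho_i=(2A+1)^i\rho_0$. Balls are closed and taken in $S$. For $x\in S$, let $i(x)<k$ be the least $i\ge0$ with $\#B(x,\rho_{i+1})\le m^{(i+1)/k}$. For this $i$ we also have $\#B(x,\rho_i)\ge m^{i/k}$.

Let $Z_i$ be a maximal subset of $\{x:i(x)=i\}$ with mutual distances greater than $2\rho_i$. The balls $B(z,\rho_i)$, $z\in Z_i$, are disjoint. Hence at most $m^{1/k}$ points of $Z_i$ lie within distance $2A\rho_i$ of a given point of $Z_i$. Greedy coloring splits $Z_i$ into at most $m^{1/k}$ sets that are $2A\rho_i$-separated. The balls of radius $\rho=2\rho_i$ about $Z_i$ cover $\{x:i(x)=i\}$.
\end{proof}

\section{A maximal product estimate with decay in three parameters}\label{sec:product}

\subsection{Computation of the exponents}

For a piece $\pi=(\bb,I)$, write $|z|_\pi=|z|_{s_I,\delta}$, $T=\{|z|_\pi\le1\}$ and $B_j=b_j(\delta)$. Thus
\[
 (B_0,\dots,B_n)=(\lambda,\lambda/\delta,b_2,\dots,b_n),\qquad |T|\sim(B_0\cdots B_n)^{-1}.
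\]
The definitions give
\begin{equation}\label{eq:identities}
 \delta_1^2=\Lambda\delta^2/\lambda,\qquad
 \delta_1\delta\,b_1\cdots b_n\sim\Lambda\delta^2\lambda^{-2}|T|^{-1}.
\end{equation}
Tile $\R^{n+1}$ by lattice translates $Q$ of $T$. Since $|(0,1)|_\pi\lesssim N$, the set $Q^+$ of Lemma~\ref{lem:bernstein} lies in a fixed concentric dilate $Q^*$ of $Q$. Define $H$ and $\mu$ by
\begin{equation}\label{eq:H}
 H^p|T|=\delta^p\lambda^{-\min(2,p/2)},\qquad \mu=H(N|T|)^{1/q}.
\end{equation}

\begin{lemma}\label{lem:exponents}
We have $\mu^q\prod_{j=3}^nK_j^{(q-D_j)_+}\lesssim G^{-1}$.
\end{lemma}

\begin{proof}
Note that $B_i=\lambda\prod_{j=3}^nK_j^{\min(i,j)}$. With $V_j=\sum_{i=1}^n\min(i,j)=nj-j(j-1)/2$, this gives
\begin{equation}\label{eq:NT}
 \delta=\prod_{j\ge3}K_j^{-1},\qquad N=\lambda\prod_{j\ge3}K_j^j,\qquad |T|^{-1}\sim\lambda^{n+1}\prod_{j\ge3}K_j^{V_j}.
\end{equation}
Therefore $\mu\sim\lambda^{\kappa}\prod_{j\ge3}K_j^{-\kappa_j}$, where
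\[
 \kappa=\frac{n+1}p-\frac nq-\min\Bigl(\frac2p,\frac12\Bigr),\qquad
 \kappa_j=1-\frac jq-V_j\Bigl(\frac1p-\frac1q\Bigr).
\]
Condition \eqref{eq:edge} implies $1<q/p\le n/(n-1)$. Hence $\kappa\le0$ if $p\ge4$. If $p<4$, then $n=3$ and $\kappa=1/2-2/p<0$.

Condition \eqref{eq:edge} also says that $\kappa_n=0$, so $q\kappa_j\ge1$ for $j<n$. For $3\le j\le n$ we have $V_j\le(n-1)j$, and so
\[
 q\kappa_j-(q-D_j)=D_j-j-V_j(q/p-1)\ge D_j-2j\ge1.
\]
Thus $q\kappa_j-(q-D_j)_+$ is at least $1$ for $j<n$ and equals $0$ for $j=n$.
\end{proof}

\subsection{Concentration of a single piece}

We need an estimate for one piece with no $\varepsilon$-loss in $\lambda$. The first step is a kernel bound.

\begin{lemma}\label{lem:kernel}
Let $J\subset I$ be an interval with $|J|=\delta_1$ or $|J|\le c\delta$. The kernel $\mathcal K$ of $(\psi\A_J)(\psi\A_J)^*$ satisfies
\[
 |\mathcal K(z,z')|\lesssim_\Lambda\delta^2\lambda^{-2}|T|^{-1}(1+|z-z'|_\pi)^{-1/2}.
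\]
\end{lemma}

\begin{proof}
The kernel is an integral over $s,s'\in J$. By Lemma~\ref{lem:profile}(c), only $|s-s'|\lesssim\delta_1$ contributes. The integrand is bounded by a constant times
\[
 \psi(t)\psi(t')(\omega_s*\omega_{s'})(x-x'-t\gamma(s)+t'\gamma(s')).
\]
By \eqref{eq:compare}, $\omega_s*\omega_{s'}\lesssim\omega_s$ and $|\Gamma(s')-\Gamma(s)|_{s,\delta_1}\lesssim b_0(\delta_1)=\Lambda$. Replacing $\gamma(s')$ by $\gamma(s)$ therefore costs $(1+\Lambda|t'|)^E$, and $\psi(t')$ absorbs the growth in $t'$. Put $Z_j(s)=B_j\,(z-z')_j(s)$ and $Y=(Z_2,\dots,Z_n)$. We get
\[
 |\mathcal K(z,z')|\lesssim_\Lambda\delta_1b_1\cdots b_n\int_I(1+|Y(s)|)^{-E}\dd s.
\]

Let $D=|z-z'|_\pi$, so that $|Z|\sim D$ on $I$. With $\partial=\delta\,\mathrm d/\mathrm ds$, differentiation of the expansion of $z-z'$ gives $\partial Z_0=0$ and
\[
 \partial Z_j=-\frac{\delta B_j}{B_{j-1}}Z_{j-1}-\frac{\delta B_j}{B_n}e_j(s)Z_n,\qquad1\le j\le n.
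\]
The coefficients and their derivatives are bounded, so $|\partial^kZ|\lesssim D$ for $k\le3$. The first coefficient equals $-1$ for $j=1,2$. These two equations express $Z_1$ and $Z_0$ through $Y,\partial Y,\partial^2Y$, so
\[
 |Y|+|\partial Y|+|\partial^2Y|\gtrsim D.
\]
Hence $I$ splits into $O(1)$ intervals, on each of which one component of $Y$, $\partial Y$ or $\partial^2Y$ has modulus $\gtrsim D$. The elementary sublevel set estimate gives $|\{s\in I:|Y|\le\alpha\}|\lesssim\delta(\alpha/D)^{1/2}$. So the last integral is $O(\delta(1+D)^{-1/2})$, and \eqref{eq:identities} finishes the proof.
\end{proof}

\begin{proposition}\label{prop:single}
Let $\norm f_p\le1$, $v=\psi\A_\pi f$ and $w=\W_If$. Then $|v|\lesssim_\Lambda H$, and for every set $\mathcal Q$ of $m$ tiles,
\begin{equation}\label{eq:tiles}
 \sum_{Q\in\mathcal Q}\sup_{Q^*}\Phi_p(v,w)\lesssim_\Lambda m^\varepsilon H^p.
\end{equation}
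\end{proposition}

\begin{proof}
The multiplier of $\A_\pi$ is $O(\delta_1)$ and has $L^1$ norm $O(\delta b_1\cdots b_n)$. By Cauchy--Schwarz and \eqref{eq:identities}, $|v|^2\lesssim_\Lambda\delta^2\lambda^{-2}|T|^{-1}\norm f_2^2$. Interpolation with $|v|\lesssim\delta\norm f_\infty$ gives $|v|\lesssim_\Lambda H$.

The Fourier transform of $v$ is supported where $|\zeta|^*_{s_I,\delta}\lesssim1$. A reproducing formula and \eqref{eq:majorant} give
\[
 \Phi_p(v,w)(z)\lesssim|T|^{-1}\int\Phi_p(v,w)(z')(1+|z-z'|_\pi)^{-n-2}\dd z'.
\]
Summing over translates of $\mathcal Q$, we see that \eqref{eq:tiles} follows if the integral of $\Phi_p(v,w)$ over any $m$ tiles is $\lesssim_\Lambda m^\varepsilon H^p|T|$.

Apply Lemma~\ref{lem:cluster} to the centers of the tiles, with the metric $\log(1+|z-z'|_\pi)$, $A=4n+10$ and $\rho_0=\log(Cm)$, where $C$ is large. For one class, let $R$ be the power of $4$ in $[e^\rho,4e^\rho)$. Its tiles lie in at most $m$ sets $\{|z-z^i|_\pi\le R\}$, and
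\[
 Cm\le R\le(Cm)^{C_\varepsilon},\qquad |z^i-z^l|_\pi\ge R^{2n+4}\quad(i\ne l).
\]
Let $\eta_i=\psi_{s_I,\delta,R}(\cdot-z^i)$ and $\eta=\sum_i\eta_i$. Then $\eta\lesssim1$, and $\eta\ge1$ on the tiles of the class. It suffices to prove, for every $\varepsilon'>0$, that
\begin{equation}\label{eq:sparse}
 \int\Phi_p(\eta v,w)\lesssim_\Lambda R^{\varepsilon'}H^p|T|.
\end{equation}

Let $h=\max(\delta_1,\delta R^{-1/2})$. For $J\in\D(h)$ with $J\subset I$, put $v_J=\psi\A_Jf$. Multiplication by $\eta$ changes $g_j(s)$, $s\in I$, by $O(B_j/R)$. We have $B_0/R\le b_0(h)$, and $B_j/R\le R^{-1/2}b_j(h)$ for $j\ge1$. Since $R$ is large, Lemma~\ref{lem:dec} applies to $\eta v_J$ and $\W_Jf$ with $h'=\delta$. As $D_2=4$ and $|v_J|\lesssim\W_Jf$, it gives
\begin{equation}\label{eq:afterdec}
 \int\Phi_p(\eta v,w)\lesssim R^{\varepsilon'}(\delta/h)^{(p-4)_+}\sum_J\int\eta|v_J|^p.
\end{equation}

We bound the last sum by interpolation. Fix $J$ and let $S_i=\eta_i^{1/2}\psi\A_J$, acting from $L^2(\R^n)$ to $L^2(\R^{n+1})$. Since $\int\sup_x\eta_i\dd t\lesssim R/\lambda$, \eqref{eq:L2} and \eqref{eq:identities} give $\norm{S_i}^2\lesssim_\Lambda\delta^2\lambda^{-2}R$. For $i\ne l$ we use
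\[
 (1+|z-z'|_\pi)^{-1}\le R^{-2n-4}(1+|z-z^i|_\pi)(1+|z'-z^l|_\pi)
\]
and $\int\eta_i(z)(1+|z-z^i|_\pi)\dd z\lesssim R^{n+2}|T|$. By Lemma~\ref{lem:kernel}, the Hilbert--Schmidt norm of $S_iS_l^*$ is $\lesssim_\Lambda\delta^2\lambda^{-2}$. There are at most $m\le R$ indices. Schur's test for the operator matrix $(S_iS_l^*)$ yields
\[
 \int\eta|v_J|^2=\sum_i\norm{S_if}_2^2\lesssim_\Lambda\delta^2\lambda^{-2}R\norm f_2^2.
\]
By \eqref{eq:L2} alone, the same bound holds with $\lambda$ in place of $R$. Note that $\min(R,\lambda)\le\Lambda(\delta/h)^2$. The function $v_J$ depends only on the restriction of $\widehat f$ to $\bigcup_{s\in J}\{\xi:y(\xi,s)\in U_\bb\}$, and these sets have bounded overlap by Lemma~\ref{lem:profile}(c). Therefore
\[
 \sum_J\int\eta|v_J|^2\lesssim_\Lambda\delta^2\lambda^{-2}(\delta/h)^2\norm f_2^2.
\]
Interpolating with $|v_J|\lesssim h\norm f_\infty$, we obtain
\[
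 \sum_J\int\eta|v_J|^p\lesssim_\Lambda\delta^p\lambda^{-2}(\delta/h)^{4-p}.
\]
So \eqref{eq:afterdec} is $\lesssim_\Lambda R^{\varepsilon'}\delta^p\lambda^{-2}(\delta/h)^{(4-p)_+}$. Since $\delta/h\le\lambda^{1/2}$, this proves \eqref{eq:sparse}.
\end{proof}

\begin{corollary}\label{cor:concentration}
In the setting of Proposition~\ref{prop:single},
\begin{equation}\label{eq:Phiq}
 N\int\Phi_q(v,w)\lesssim_\Lambda\mu^q.
\end{equation}
Moreover, for each integer $m\ge0$ there is a union $Y$ of at most $m$ tiles such that
\begin{equation}\label{eq:tail}
 \Norm{\sup_t\one_{Y^c}|\A_\pi f|}_q\lesssim_\Lambda\Xi\,(1+m)^{-c}.
\end{equation}
\end{corollary}

\begin{proof}
Let $\tilde v=\psi N^{-1}\partial_t\A_\pi f$ and $\beta_Q=\sup_{Q^*}(\Phi_p(v,w)+\Phi_p(\tilde v,w))$. By \eqref{eq:tiles}, the nonzero $\beta_Q$ can be arranged in decreasing order, with $\beta_{Q_k}\lesssim_\Lambda k^{\varepsilon-1}H^p$. Since $|v|\lesssim w$ and $q>p$, we have $\Phi_q(v,w)\lesssim\Phi_p(v,w)^{q/p}$, and likewise for $\tilde v$. Fix $\varepsilon$ with $(1-\varepsilon)q/p>1$. Then
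\[
 N\sum_{k>m}\int_{Q_k^*}\bigl(\Phi_q(v,w)+\Phi_q(\tilde v,w)\bigr)
 \lesssim N|T|\sum_{k>m}\beta_{Q_k}^{q/p}\lesssim_\Lambda\mu^q(1+m)^{1-(1-\varepsilon)q/p}.
\]
The case $m=0$ gives \eqref{eq:Phiq}. For \eqref{eq:tail}, take $Y=Q_1\cup\dots\cup Q_m$ and apply Lemma~\ref{lem:bernstein}, using $\norm{\sup_tw}_q\le\B$ and $\mu^q\lesssim G^{-1}$.
\end{proof}

\subsection{Interaction of two pieces}

Let $\Pi(x,t)=x$. Primed quantities refer to $\pi'$.

\begin{lemma}\label{lem:planks}
Let $Q,Q'$ be tiles for pieces $\pi,\pi'$ of the same shape. With $X=N|T|$ and $X'=N'|T'|$,
\[
 |\Pi(Q\cap Q')|\lesssim e^{-c\,d(\pi,\pi')}(XX')^{1/2}.
\]
\end{lemma}

\begin{proof}
Assume $N\ge N'$, and let $\Theta=|\Pi(Q\cap Q')|/(XX')^{1/2}$. Put
\[
 \alpha=\log\frac\lambda{\lambda'},\quad \beta=\log\frac\delta{\delta'},\quad
 \sigma=\log\Bigl(1+\frac{|s_I-s_{I'}|}{\delta'}\Bigr),\quad
 \nu=-n\alpha+\frac{n(n-1)}2\beta.
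\]
The shapes agree and $K_n=1/(G\delta)$. So \eqref{eq:NT} gives $X/X'\sim e^\nu$ and $\alpha-n\beta=\log(N/N')\ge0$. It follows that $\nu\le-\frac{n+1}2\alpha$. Hence $\alpha_+\le|\nu|/2$, and
\begin{equation}\label{eq:alpha}
 \alpha=2\alpha_+-|\alpha|\le|\nu|-|\alpha|.
\end{equation}

Over each point of $\Pi Q$, the set $Q^*$ contains a vertical segment of length $1/N$. Thus $|\Pi Q|\lesssim X$, and similarly $|\Pi Q'|\lesssim X'$. This gives
\begin{equation}\label{eq:first}
 \Theta\lesssim e^{-|\nu|/2}.
\end{equation}
In the same way, $|\Pi(Q\cap Q')|\lesssim N|Q^*\cap Q'^*|$. The set $Q^*$ is a disjoint union of segments $\{z+u\Gamma(s_I):|u|\le C/\lambda\}$. Since $B_j'\ge\lambda'/\delta'$ for $j\ge1$,
\[
 |\Gamma(s_I)|_{\pi'}\gtrsim\lambda'+\frac{\lambda'}{\delta'}|\gamma(s_I)-\gamma(s_{I'})|\gtrsim\lambda'e^\sigma.
\]
So $Q'^*$ contains a fraction $O(e^{\alpha-\sigma})$ of each segment. By \eqref{eq:alpha},
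\begin{equation}\label{eq:second}
 \Theta\lesssim e^{\nu/2+\alpha-\sigma}\le e^{3|\nu|/2-|\alpha|-\sigma}.
\end{equation}
The geometric mean of \eqref{eq:first} and \eqref{eq:second} with weights $4/5$ and $1/5$ gives $\Theta\lesssim e^{-(|\nu|+|\alpha|+\sigma)/10}$. Finally, $|\beta|\le|\nu|+|\alpha|$ and $d(\pi,\pi')\lesssim1+|\alpha|+|\beta|+\sigma$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:product}]
Normalize $\norm f_p=\norm{f'}_p=1$, and write $u=\A_\pi f$, $u'=\A_{\pi'}f'$ and $d=d(\pi,\pi')$. Let $Y,Y'$ be the sets from Corollary~\ref{cor:concentration} for an integer $m\ge1$. For $1\le t\le2$,
\[
 |uu'|\lesssim_\Lambda HH'\one_{Y\cap Y'}+\one_{Y^c}|u|\,|u'|+|u|\,\one_{Y'^c}|u'|.
\]
Take the supremum in $t$ and the $L^{q/2}$ norm. By Lemma~\ref{lem:planks}, the first term contributes $O(m^2\mu\mu'e^{-cd})$, and $\mu,\mu'\lesssim\Xi$ by Lemma~\ref{lem:exponents}. For the other terms use H\"older's inequality and \eqref{eq:tail}, once with $m$ and once with $0$. The total is
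\[
 \lesssim_\Lambda\Xi^2\bigl(m^2e^{-cd}+m^{-c}\bigr).
\]
The choice $m=\lceil e^{cd/4}\rceil$ proves \eqref{eq:product}, with a smaller $c$.
\end{proof}

\section{Summation of the pieces and the maximal estimate}\label{sec:sum}

\subsection{A square expansion over clusters}

\begin{proposition}\label{prop:sum}
For any set $S$ of pieces of one shape,
\[
 \Norm{\sup_t\Bigl|\sum_{\pi\in S}\A_\pi f_\pi\Bigr|}_q\lesssim_\Lambda\Xi\Bigl(\sum_{\pi\in S}\norm{f_\pi}_p^p\Bigr)^{1/p}.
\]
\end{proposition}

\begin{proof}
Define $p_*\in(p,q)$ by $1/p_*=\theta/q+(1-\theta)/p$. We claim that if $\#S=m$ and all $\norm{f_\pi}_p\le1$, then
\begin{equation}\label{eq:count}
 \Norm{\sup_t\Bigl|\sum_{\pi\in S}\A_\pi f_\pi\Bigr|}_q\lesssim_\Lambda\Xi\,m^{1/p_*+\varepsilon}.
\end{equation}
This implies the proposition. Indeed, if $\sum\norm{f_\pi}_p^p=1$, then $O(2^{kp})$ pieces have $\norm{f_\pi}_p\sim2^{-k}$, and $\sum_{k\ge0}2^{-k}2^{kp(1/p_*+\varepsilon)}$ converges for small $\varepsilon$.

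First consider $k$ pieces with the same profile, whose intervals lie in one dyadic interval of length $R\delta$. Let $u=\sum\A_\pi f_\pi$ and $w=\sum\W_If_\pi$. Lemma~\ref{lem:dec} with $h=\delta$, together with \eqref{eq:Phiq} and Lemma~\ref{lem:exponents}, gives
\[
 N\int\Phi_q(\psi u,w)\lesssim_\Lambda R^{\varepsilon'}k\mu^q\prod_{j\ge3}K_j^{(q-D_j)_+}\lesssim R^{\varepsilon'}kG^{-1}
\]
for every $\varepsilon'>0$. The same holds for $N^{-1}\partial_tu$. The intervals do not overlap, so $w\le\W_{[0,1]}(\max_\pi|f_\pi|)$ and $\norm{\sup_tw}_q\le\B k^{1/p}$. Lemma~\ref{lem:bernstein} yields $\norm{\sup_t|u|}_q\lesssim_\Lambda\Xi R^{\varepsilon'}k^{1/p_*}$.

Next let $\mathcal C\subset S$ lie in a ball of radius $\rho\ge1$ for the metric \eqref{eq:metric}. It involves $O(\rho^2)$ profiles. For each of them, the intervals lie in $O(1)$ dyadic intervals of length $O(e^\rho\delta)$. Hence $u_{\mathcal C}=\sum_{\pi\in\mathcal C}\A_\pi f_\pi$ satisfies, for every $\varepsilon'>0$,
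\begin{equation}\label{eq:onecluster}
 \Norm{\sup_t|u_{\mathcal C}|}_q\lesssim_\Lambda\Xi\,e^{\varepsilon'\rho}(\#\mathcal C)^{1/p_*}.
\end{equation}

Now apply Lemma~\ref{lem:cluster} to $S$, with $\rho_0=\log(3m)$ and $A=2+2/c$, where $c$ is the constant in \eqref{eq:product}. Each class is a disjoint union of clusters $\mathcal C$ of radius $\rho$. Pieces in different clusters are at distance at least $2\rho/c$. Expanding the square gives
\[
 \Bigl(\sum_{\mathcal C}|u_{\mathcal C}|\Bigr)^2\le\max_{\mathcal C}|u_{\mathcal C}|^2+2\sum_{\mathcal C\ne\mathcal C'}|u_{\mathcal C}u_{\mathcal C'}|,
\]
because every diagonal term except the largest is dominated by its own cross term with the largest. We bound the maximum by the $\ell^q$ sum and use \eqref{eq:onecluster} and $q\ge p_*$. To the cross terms we apply Proposition~\ref{prop:product}. This gives
\[
 \Norm{\sup_t\Bigl|\sum_{\mathcal C}u_{\mathcal C}\Bigr|}_q^2
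 \lesssim_\Lambda\Xi^2\bigl(e^{2\varepsilon'\rho}m^{2/p_*}+m^2e^{-2\rho}\bigr).
\]
We have $3m\le e^\rho\le(3m)^{C_\varepsilon}$. Take $\varepsilon'=\varepsilon/C_\varepsilon$ and sum over the $O(m^\varepsilon)$ classes. This proves \eqref{eq:count}, with $2\varepsilon$ in place of $\varepsilon$.
\end{proof}

\subsection{Almost orthogonality of the data}

\begin{lemma}\label{lem:data}
Fix a shape. There are smooth Fourier multipliers $P_\pi$ with $\A_\pi=\A_\pi P_\pi$ and
\[
 \sum_\pi\norm{P_\pi f}_p^p\lesssim_\Lambda\norm f_p^p,
\]
where the sum is over the pieces of that shape.
\end{lemma}

\begin{proof}
By \eqref{eq:compare}, the set $\Omega_\pi=\bigcup_{s\in I}\{\xi:y(\xi,s)\in U_\bb\}$ is uniformly bounded in the coordinates $(g_j(s_I)/B_j)_{j=1}^n$. Let $0<\epsilon_0\le2^{-n-2}$ be a constant to be chosen. Mollifying the indicator of a small neighborhood of $\Omega_\pi$ in these coordinates gives a multiplier $P_\pi$ that equals $1$ on $\Omega_\pi$ and has a kernel of $L^1$ norm $O(1)$. We can arrange that for each $\xi$ in its support there are $s\in I$ and $y^0\in U_\bb$ with
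\begin{equation}\label{eq:near}
 |g_j(s)-y_j^0|\le\epsilon_0B_j\qquad(1\le j\le n).
\end{equation}
By interpolation between $L^2$ and $L^\infty$, it suffices to show that each $\xi$ lies in $O(\log2\Lambda)$ of these supports.

Condition \eqref{eq:near} implies $y(\xi,s)\in U_\bb(\delta,2^{n+2})$. By Lemma~\ref{lem:profile}(c), there are $O(1)$ intervals $I$ for each profile. If $N>1$, the last corner $j$ has $b_j=N$ and $\delta_j=1$. So $N\sim1+|\xi|$, and $N$ takes $O(1)$ values. It remains to count the values of $\sigma=\delta_{n-1}$ for fixed $N$. Splitting $[0,1]$ into $O(1)$ short intervals, we reduce to the following claim. If $\xi$ satisfies \eqref{eq:near} for $(\pi,s)$ and $(\pi',s')$, if $N=N'$ and $\sigma'<\sigma$, and if $\ell=|s-s'|$ is less than a small constant, then $\sigma\lesssim\Lambda\sigma'$.

The constants in the rest of the proof do not depend on $\epsilon_0$. We have $B_j'\le N\sigma'^{\,n-j}$ for all $j$, and in particular $N\sigma'^{\,n}\ge1$. Taylor expansion about $s'$ gives
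\[
 |g_j(s)|\lesssim N(\ell+\sigma')^{n-j}\qquad(1\le j\le n).
\]
Now $|g_j(s)|\gtrsim b_j$ at every corner $j\ge2$ of $\bb$. If $2$ is not a corner, then $\delta_1=\delta$ and this holds at every corner. Apply Lemma~\ref{lem:profile}(a), with $i=2$ if $2$ is a corner and $i=0$ otherwise. It gives $b_j\lesssim N(\ell+\sigma')^{n-j}$ for $j\ge2$. The case $j=n-1$ reads $\sigma\lesssim\ell+\sigma'$. So we may assume that $\ell\ge C\sigma'$ with $C$ large, and then $\sigma\lesssim\ell$.

Since $\sigma'<1$, the index $n$ is a corner of $\bb'$, and $|g_n(s')|\sim N$. Taylor expansion now gives
\[
 g_1(s)=g_n(s')\frac{(s-s')^{n-1}}{(n-1)!}+O(N\sigma'\ell^{n-2}+N\ell^n),
\]
so $|g_1(s)|\gtrsim N\ell^{n-1}$. On the other hand, $B_1\le N\sigma^{n-1}\lesssim N\ell^{n-1}$. If $\epsilon_0$ is small, \eqref{eq:near} forces $b_1\gtrsim N\ell^{n-1}$. As $b_2\lesssim N\ell^{n-2}$, we conclude that
\[
 \Lambda=b_1^2/b_2\gtrsim N\ell^n\ge(\ell/\sigma')^n.
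\]
Thus $\sigma\lesssim\ell\lesssim\Lambda\sigma'$.
\end{proof}

\subsection{Passage to the maximal operator}\label{sec:close}

It remains to bound $\B$. Let $\J_k=[2^{-k-2},1-2^{-k-2}]$ for $k\ge0$. For a profile $\cc$, define
\[
 \mathcal N_{\cc,k}f(x)=\sup_t\int_{\J_k}\int_{[-1,1]^n}
 \Bigl|f\Bigl(x-t\gamma(s)-\sum_{j=1}^n\frac{u_j}{c_j}\gamma^{(j)}(s)\Bigr)\Bigr|\dd u\dd s,
\]
and let
\[
 \mathfrak C(k,L)=1+\max_{c_n\le L}\norm{\mathcal N_{\cc,k}}_{L^p\to L^q}.
\]
Since $\mathcal N_{\cc,k}f\lesssim L^n|f|*\one_{B(0,C)}$, we have the a priori bound $\mathfrak C(k,L)\lesssim L^n$.

\begin{lemma}\label{lem:tails}
The constant $\B$ can be taken finite. If $\J=\J_k$, one can take $\B\lesssim\mathfrak C(k,N_*)$.
\end{lemma}

\begin{proof}
We have $\omega_s\lesssim\sum_{l\ge0}2^{-lE}b_1\cdots b_n\one_{\{|(x,0)|_{s,\delta_1}\le2^l\}}$. If $2^l\delta_0\le1$, the profile $\cc$ with ratios $\min(1,2^l\delta_j)$ satisfies $2^{-ln}b_j\le c_j\le2^{-l}b_j$ for $j\ge1$. So the $l$th term contributes $O(2^{l(n^2-E)}\mathcal N_{\cc,k}f)$ to $\sup_t\W_{[0,1]}f$.

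If $2^l\delta_0>1$, then $b_1\cdots b_n\le2^{ln^2}$. The contribution is then $O(2^{l(n^2-E)}|f|*\one_{B(0,C2^l)})$, with $L^q$ norm $O(2^{l(n^2+n-E)}\norm f_p)$. Both series converge. For general $\J$, the same argument with the a priori bound gives finiteness.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $c_n\le L$, and let $f\ge0$ be a Schwartz function. Choose a smooth $\chi_k$ with $\one_{\J_k}\le\chi_k\le\one_{\J_{k+1}}$ and $|\chi_k^{(i)}|\lesssim_i2^{ki}$. Majorizing the indicator of $[-1,1]^n$ by $\prod_j\psi(u_j)$, we get
\[
 \mathcal N_{\cc,k}f(x)\lesssim\sup_t\Bigl|\sum_\bb\iint e^{i(x-t\gamma(s))\cdot\xi}a_\bb(y(\xi,s),s)\widehat f(\xi)\dd\xi\dd s\Bigr|,
\]
where
\[
 a_\bb(y,s)=\chi_k(s)\phi_\bb(y)\prod_{j=1}^n\widehat\psi(y_j/c_j).
\]
By Lemma~\ref{lem:profile}(a), $a_\bb=0$ unless $b_j\le2^{n+1}c_j$ for all $j$. Hence $|\partial_y^\alpha\partial_s^ia_\bb|\lesssim_{\alpha,i}2^{ki}b^{-\alpha}$. We use the preceding results with $\J=\J_{k+1}$ and $N_*=2^{n+1}L$.

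If $\Lambda>1$, then $1$ is a corner, so $|y_1|\sim b_1$ on the support of $a_\bb$. An integration by parts in $s$ replaces $a_\bb$ by
\[
 \frac1{it}\Bigl(\partial_s+\sum_{j<n}y_{j+1}\partial_{y_j}+\sum_{j=1}^ne_j(s)y_j\partial_{y_n}\Bigr)\frac{a_\bb}{y_1}.
\]
Since $b_{j+1}/b_j\le1/\delta_1$ for $j\ge1$, this multiplies the symbol bounds by $O(2^k/(b_1\delta_1))=O(2^k/\Lambda)$. After $M$ steps, the amplitude is $C_Mt^{-M}2^{kM}\Lambda^{-M}$ times a symbol of type $\bb$. If $\Lambda=1$, then $a_\bb$ is already a bounded multiple of such a symbol.

Group the profiles by shape and split the $s$-integral over $I\in\D(\delta)$. Apply Proposition~\ref{prop:sum} with $f_\pi=P_\pi f$, and then Lemmas~\ref{lem:data} and~\ref{lem:tails}. We obtain
\[
 \norm{\mathcal N_{\cc,k}f}_q\lesssim_M2^{kM}\,\mathfrak C(k+1,2^{n+1}L)^{1-\theta}\,\norm f_p\sum_{\text{shapes}}\Lambda^{C-M}G^{-\theta/q}.
\]
Here $C$ does not depend on $M$, so we fix $M>C$. The parameters $\Lambda,K_3,\dots,K_{n-1}\ge1$ are powers of two and $G=K_3\cdots K_{n-1}$, so the sum converges. By positivity and density,
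\[
 \mathfrak C(k,L)\le C_12^{kM}\,\mathfrak C(k+1,2^{n+1}L)^{1-\theta}.
\]
Iterating $k$ times and using the a priori bound gives
\[
 \mathfrak C(0,L)\le\prod_{i<k}\bigl(C_12^{iM}\bigr)^{(1-\theta)^i}\cdot\bigl(C2^{n(n+1)k}L^n\bigr)^{(1-\theta)^k}.
\]
As $k\to\infty$, the product converges and the last factor tends to $1$. Thus $\mathfrak C(0,L)\lesssim1$ uniformly in $L$.

Finally, take $c_j=2^{lj}$. For a Schwartz function $f$, continuity gives $\M f\lesssim\liminf_{l\to\infty}\mathcal N_{\cc,0}f$. Fatou's lemma yields \eqref{eq:main}.
\end{proof}

\appendix
\section{Derivation of the exponents and the full type set}

We prove Corollary~\ref{cor:type}, with the original $\gamma$ and $\chi$. The examples are of a standard kind; compare \cite{BDH,KLO1}.

\subsection{Sufficiency}
Every off-diagonal point of $\mathcal T_n$ lies on a segment from $(0,0)$ to a point satisfying \eqref{eq:edge}. Linearize the supremum and interpolate Theorem~\ref{thm:main} with the $L^\infty$ bound. This gives all such points, including the edge $q=np/(n-1)$, $p\ge p_n$. The values of $\M f$ on a unit cube depend only on the values of $f$ on a fixed dilate of that cube. So an $L^p\to L^q$ bound with $q>p$ implies an $L^p\to L^p$ bound, and we recover the known diagonal range $p>n$.

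\subsection{Necessity}
Sums of distant translates show that $q\ge p$. If $f$ is a bump function equal to $1$ on the $\delta$-neighborhood of $-\gamma(\supp\chi)$, then $\M f\gtrsim1$ on $B(0,\delta)$. This forces
\begin{equation}\label{eq:nec1}
 \frac nq\ge\frac{n-1}p.
\end{equation}

There is $s_0$ with $\chi(s_0)>0$ such that $\gamma(s_0)$ is not in the span of $\gamma'(s_0),\dots,\gamma^{(n-1)}(s_0)$. Otherwise $\gamma=\sum_{j=1}^k\alpha_j\gamma^{(j)}$ on some interval, with $1\le k<n$ and $\alpha_k\not\equiv0$. Differentiating and comparing coefficients of $\gamma^{(k+1)}$ gives $\alpha_k\equiv0$, a contradiction.

Use coordinates $x=\sum_jx_j\gamma^{(j)}(s_0)$, and let $\mathcal R=\{x:|x_j|\le\delta^j\text{ for all }j\}$. If $f$ is a bump function equal to $1$ on $C\mathcal R$, then $\M f\gtrsim\delta$ on $\mathcal R+[1,2]\gamma(s_0)$. This set has measure $\gtrsim\delta^{n(n-1)/2}$, so
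\begin{equation}\label{eq:nec2}
 1+\frac{n(n-1)}{2q}\ge\frac{n(n+1)}{2p}.
\end{equation}
Equality holds in both \eqref{eq:nec1} and \eqref{eq:nec2} exactly at $(p_n,q_n)$. Together with $q\ge p$, these inequalities define $\mathcal T_n$.

To exclude $p=q=n$, note that \eqref{eq:main} extends to nonnegative lower semicontinuous functions by monotone convergence. The function
\[
 f(x)=\frac{\one_{\{|x|<1\}}}{|x_n|^{1/n}\log(e+1/|x_n|)}
\]
belongs to $L^n$. For $x$ near $\frac32\gamma(s_0)$, choose $t\in[1,2]$ so that the last coordinate of $x-t\gamma(s_0)$ vanishes. The last coordinate of $x-t\gamma(s)$ then has size $|s-s_0|^n$ near $s_0$, and $A_tf(x)=\infty$. So $\M f=\infty$ on an open set, and the proof is complete. \qed

\begin{thebibliography}{99}

\bibitem{ALW} B. An, W. Li and H. Wang, \emph{Endpoint maximal estimates for the half-wave propagator}, arXiv preprint, October 2026.

\bibitem{BDH} D. Beltran, J. Duncan and J. Hickman, \emph{Off-diagonal estimates for the helical maximal function}, Proc. Lond. Math. Soc. (2024); arXiv:2305.17133.

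\bibitem{BGHS} D. Beltran, S. Guo, J. Hickman and A. Seeger, \emph{Sharp $L^p$ bounds for the helical maximal function}, Amer. J. Math. (2025); arXiv:2102.08272.

\bibitem{Bou} J. Bourgain, \emph{Averages in the plane over convex curves and maximal operators}, J. Analyse Math. \textbf{47} (1986), 69--85.

\bibitem{BDG} J. Bourgain, C. Demeter and L. Guth, \emph{Proof of the main conjecture in Vinogradov's mean value theorem for degrees higher than three}, Ann. of Math. \textbf{184} (2016), 633--682.

\bibitem{CLPY} A. Carbery, Z. K. Li, Y. Pang and P.-L. Yung, \emph{A weighted formulation of refined decoupling and inequalities of Mizohata--Takeuchi-type for the moment curve}, arXiv:2510.04345.

\bibitem{GMO} S. Gan, D. Maldague and C. Oh, \emph{Sharp local smoothing estimates for curve averages}, arXiv:2507.09696.

\bibitem{GOS} S. Gan, C. Oh and J. Shin, \emph{Sharp helical maximal estimates in all dimensions}, arXiv:2610.37250.

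\bibitem{GLYZ} S. Guo, Z. K. Li, P.-L. Yung and P. Zorin-Kranich, \emph{A short proof of $\ell^2$ decoupling for the moment curve}, Amer. J. Math. \textbf{143} (2021); arXiv:1912.09798.

\bibitem{GIOW} L. Guth, A. Iosevich, Y. Ou and H. Wang, \emph{On Falconer's distance set problem in the plane}, Invent. Math. \textbf{219} (2020), 779--830.

\bibitem{KLO1} H. Ko, S. Lee and S. Oh, \emph{Maximal estimates for averages over space curves}, Invent. Math. \textbf{228} (2022), 991--1035.

\bibitem{KLO2} H. Ko, S. Lee and S. Oh, \emph{Sharp smoothing properties of averages over curves}, Forum Math. Pi \textbf{11} (2023), e4.

\bibitem{Lee} S. Lee, \emph{Endpoint estimates for the circular maximal function}, Proc. Amer. Math. Soc. \textbf{131} (2003), 1433--1442.

\bibitem{LZ} S. Lee and S. Zhao, \emph{The strong type endpoint estimate for the local spherical maximal function}, arXiv:2610.27803.

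\bibitem{OW} C. Oh and J. Woo, \emph{Improved $L^p$ bounds for the helical maximal function in dimensions $n\ge5$}, arXiv:2609.17466.

\bibitem{PS} M. Pramanik and A. Seeger, \emph{$L^p$ regularity of averages over curves and bounds for associated maximal operators}, Amer. J. Math. \textbf{129} (2007), 61--103.

\bibitem{Sch} W. Schlag, \emph{A generalization of Bourgain's circular maximal theorem}, J. Amer. Math. Soc. \textbf{10} (1997), 103--122.

\bibitem{Tao} T. Tao, \emph{The Bochner--Riesz conjecture implies the restriction conjecture}, Duke Math. J. \textbf{96} (1999), 363--375.

\end{thebibliography}

\end{document}
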